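\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\tG}{\tilde{\Gamma}}
\newcommand{\jy}{\langle y\rangle}

\begin{document}

\title{Log-log blow up at exactly $m$ points in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the focusing mass-critical nonlinear Schr\"odinger equation in any dimension, we construct solutions that concentrate at $m$ prescribed points, each with the sharp log-log law. No spectral hypothesis and no numerical input is used. The proof also extends to all dimensions the theorems of Merle and Rapha\"el on the blow up speed near the ground state mass.
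\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq1$ be arbitrary and let $p=1+\frac4d$. This paper is about the focusing mass-critical equation
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\\
u(0)=u_0\in H^1(\R^d).
\end{cases}
\end{equation}
The following quantities are conserved:
\begin{itemize}
\item Mass: $M(u)=\int|u|^2$.
\item Energy: $E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}$.
\item Momentum: $P(u)=\Im\int\bar u\nabla u$.
\end{itemize}
The symmetries we use are translations, phase rotations, the scaling $u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$, and the Galilean transformations $u\mapsto e^{i(\xi\cdot x-|\xi|^2t)}u(t,x-2\xi t)$.

\subsection{Setting of the problem and statement of the main results}

Problem \eqref{nls} is locally well posed, and a solution with finite lifespan $T$ has $\|\nabla u(t)\|_2\to\infty$ as $t\to T$. We refer to \cite{Caz} for the local theory and the Strichartz estimates. Let $Q$ be the ground state, that is, the positive radial decaying solution of $\Delta Q-Q+Q^p=0$. Blow up requires $M(u)\geq M(Q)$ \cite{W83}.

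Perelman \cite{Per} proved for $d=1$ that blow up can occur at the log-log speed
\begin{equation}\label{ell}
\|\nabla u(t)\|_2\sim\frac1{\ell(t)},\qquad \ell(t):=\Big(\frac{2\pi(T-t)}{\ln|\ln(T-t)|}\Big)^{1/2}.
\end{equation}
Merle and Rapha\"el \cite{MR05,MR03,MR04,R05,MR06,MRq} then showed that, slightly above the mass of $Q$, this regime is stable and contains all solutions of negative energy. Their theory assumes the so-called Spectral Property. It was proved for $d=1$ in \cite{MR05}. It was checked with numerical help for $d\leq10$, and for radial functions when $d=11,12$, in \cite{FMR,YRZ}. It is still a hypothesis in recent work such as \cite{MMSZ}. Without it, Kwak and Kwon \cite{KK} obtained a one-sided log-log bound for radial blow up solutions of any mass.

Solutions with several blow up points were first built by Merle \cite{M90} from pseudo-conformal bubbles; see also \cite{RSZ}, and \cite{MaR} for colliding bubbles. Log-log bubbles were glued in symmetric configurations by Planchon and Rapha\"el \cite{PR}. The closest result to ours is due to Fan \cite{Fan}. For $d=1,2$ he constructed solutions with $m$ bubbles at arbitrary points, whose scales are comparable to $\ell(t)$. His proof rests on the Merle--Rapha\"el theory and on propagation of high regularity, for which he uses that $f$ is a polynomial.

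We remove the restriction on the dimension. Say that $u$ \emph{blows up at the distinct points $x_{1,\infty},\dots,x_{m,\infty}$ with the sharp log-log law} if its lifespan $T$ is finite and there are real $\gamma_j(t)$ and $u^*\in L^2$ such that, as $t\to T$,
\begin{equation}\label{sharp}
\begin{gathered}
u(t,x)=\sum_{j=1}^m\frac{e^{i\gamma_j(t)}}{\ell(t)^{d/2}}Q\Big(\frac{x-x_{j,\infty}}{\ell(t)}\Big)+\Xi(t,x),\\
\ell(t)\|\Xi(t)\|_{H^1}\to0,\qquad \Xi(t)\to u^*\ \text{ in }L^2.
\end{gathered}
\end{equation}
In particular $|u(t)|^2\rightharpoonup|u^*|^2+M(Q)\sum_j\delta_{x_{j,\infty}}$, so mass concentrates at these points and nowhere else.

\begin{thm}\label{main}
Let $d\geq1$ and $m\geq1$, and let $x_{1,\infty},\dots,x_{m,\infty}\in\R^d$ be distinct. There is a solution of \eqref{nls} which blows up at these points with the sharp log-log law. The profiles $u^*$ of such solutions are dense in $L^2(\R^d)$.
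\end{thm}

\begin{rem}
Our data are sums of $m$ explicit bubbles and an arbitrary background $\varphi\in H^1$. The background need not be small or smooth, and it can vary in an open subset of $H^1$. Simultaneous blow up is obtained by adjusting $m-1$ scales. We do not prove that the resulting data form a manifold.
\end{rem}

For a single bubble the method gives more.

\begin{thm}\label{one}
For every $d\geq1$ there is $\alpha_*>0$ such that the following holds for $u_0\in H^1$ with $\|u_0\|_2<\|Q\|_2+\alpha_*$.
\begin{enumerate}
\item If $u$ blows up at a finite time $T$, then either it blows up at one point with the sharp log-log law, or $\liminf_{t\to T}(T-t)\|\nabla u(t)\|_2>0$.
\item If $2M(u_0)E(u_0)<|P(u_0)|^2$, in particular if $E(u_0)<0$, then $u$ blows up at one point with the sharp log-log law.
\item The set of such $u_0$ that lead to the sharp log-log law is open in $H^1$.
\end{enumerate}
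\end{thm}

Under the Spectral Property, Theorem \ref{one} is the work of Merle and Rapha\"el quoted above. The general case cannot be reached by verifying that property, because it is false for large $d$ (Appendix \ref{appB}). We use the following fact in its place. Put
\[
V=Q^{p-1},\qquad L_+=-\Delta+1-pV,\qquad L_-=-\Delta+1-V,
\]
and let $\EE$ be the completion of $C_c^\infty(\R^d)$ in the norm
\[
\|g\|_\EE^2=\|\nabla g\|_2^2+\|g\|_*^2,\qquad \|g\|_*:=\|\jy^{-2}g\|_2 .
\]

\begin{thm}[no nonzero eigenvalue, no threshold resonance]\label{spec}
Let $d\geq1$ and $\omega>0$. If real functions $g,h\in\EE$ satisfy $L_+g=\omega h$ and $L_-h=\omega g$, then $g=h=0$.
\end{thm}

\begin{rem}
The case $\omega>1$ is essentially known. Embedded eigenvalues were excluded by Collot, Germain and Pacherie \cite{CGP} for $d=1$, and by Kim \cite{Kim} in all dimensions. We include a short proof adapted to the critical power. For $d\leq10$ the whole spectrum was described by Li \cite{Li}. The new part is the range $0<\omega\leq1$ in all dimensions.
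\end{rem}

\subsection{Notation}

We write $(u,v)=\Re\int u\bar v$, $\jy=(1+|y|^2)^{1/2}$, $\Lambda=\frac d2+y\cdot\nabla$ and $\eps=\eps_1+i\eps_2$. The relation $X\lesssim Y$ means $X\leq CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. The constants $c,C>0$ may change from line to line. The number $\alpha>0$ is small and depends only on $d$, and $\delta(\alpha)$ is any quantity tending to $0$ with $\alpha$. The operators $\Pi_{\leq N}$ and $\Pi_{>N}=1-\Pi_{\leq N}$ are smooth frequency cut-offs. We fix a smooth nonincreasing function $\zeta$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Finally,
\[
\Gamma_b:=e^{-\pi/|b|}.
\]

\subsection{A quick review of the ground state and of the local virial estimate}

The function $Q$ is smooth, it decays exponentially with its derivatives, $Q_r<0$ for $r>0$, and $Q_r/Q\to-1$. We use the following classical facts \cite{W85,Kw,CGNT}. On $H^1$,
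\begin{equation}\label{W}
\begin{gathered}
L_-\geq0,\qquad \ker L_-=\R Q,\qquad \ker L_+=\operatorname{span}\{\partial_jQ\},\\
(L_+g,g)\geq0\quad\text{if }(g,Q)=0 .
\end{gathered}
\end{equation}
There is a smooth, radial, exponentially decaying $\rho$ such that
\begin{equation}\label{alg}
L_+\Lambda Q=-2Q,\quad L_-(yQ)=-2\nabla Q,\quad L_-(|y|^2Q)=-4\Lambda Q,\quad L_+\rho=|y|^2Q,
\end{equation}
and $(\rho,Q)=\frac12\|yQ\|_2^2$. We also need the standard variational characterization of $Q$, which does not involve the Spectral Property; see \cite{MR05,R05}.

\begin{lem}\label{var}
For each $\delta>0$ there is $\alpha_*>0$ with the following property. If $0\neq v\in H^1$, $\|v\|_2\leq\|Q\|_2+\alpha_*$ and $E(v)\leq\alpha_*\|\nabla v\|_2^2$, then $\|e^{-i\gamma}\lambda^{d/2}v(\lambda\cdot+x)-Q\|_{H^1}\leq\delta$ for some $\lambda,x,\gamma$.
\end{lem}

Merle and Rapha\"el write the rescaled solution as $Q_b+\eps$, where $Q_b$ is an almost self-similar profile and $b$ is the rate of contraction. The virial identity expresses the derivative of $b$, to leading order, by
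\begin{equation}\label{MRform}
\int|\nabla\eps|^2+\frac2d\int Q^{p-2}(y\cdot\nabla Q)(p\eps_1^2+\eps_2^2).
\end{equation}
The Spectral Property says that this form is coercive when $\eps_1\perp Q,\Lambda Q,yQ$ and $\eps_2\perp\Lambda Q,\Lambda^2Q,\nabla Q$. They then show that the bubble loses mass at a rate close to $\Gamma_b$, and this produces \eqref{ell}.

\subsection{Strategy and structure of the paper}

The profiles, the virial identity and the mass flux are ideas of Merle and Rapha\"el. We prove all the estimates on them that we need. From \cite{PR,Fan} we take the plan of localizing each bubble and then balancing the bubbles by a topological argument; see also \cite{CMM}. Our proof differs in three ways.

First, we never use the sign of the potential term in \eqref{MRform}. Theorem \ref{spec} implies that this term is negligible after integration in time. Second, we bound the mass flux from below with a single test function, so no radiation profile is needed. Third, we decouple the bubbles in $H^1$, by showing that local energies are almost conserved. Frequency cut-offs above the blow up scale were used for related purposes in \cite{CR,HR}.

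Sections \ref{os} and \ref{ms} state the dynamics of one and of several solitons. Section \ref{pspec} proves Theorem \ref{spec}. Sections \ref{pos} and \ref{pms} treat the two models, and Section \ref{pmain} proves Theorems \ref{main} and \ref{one}.

\section{Description of the dynamic: one soliton model}\label{os}

\subsection{The profiles}

Let $W_0=0$, and for small $b\neq0$ let
\[
W_b(y)=\frac{b^2|y|^2}4\,\zeta\Big(|y|-\frac2{|b|}+2\Big).
\]
Let $\Theta(z)=\int_0^z\sqrt{1-t^2/4}\,dt$, so that $\Theta(2)=\frac\pi2$. The next lemma is proved in Appendix \ref{appA}.

\begin{lem}\label{prof}
For small $|b|$ there are positive radial solutions $U_b$ of
\[
\Delta U_b-U_b+W_bU_b+U_b^p=0,\qquad U_0=Q,
\]
such that, with $Q_b:=U_be^{-ib|y|^2/4}$, the following holds.
\begin{enumerate}
\item The map $b\mapsto\jy^{100d}Q_b$ is $C^1$ with values in $W^{2,\infty}$. Moreover $\partial_bQ_b|_{b=0}=-\frac i4|y|^2Q$ and $|\nabla U_b|\lesssim U_b$.
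\item $\frac d{db}M(Q_b)\sim b$ for $b>0$.
\item As $b\to0$, $\ln U_b(r)=-|b|^{-1}(\Theta(|b|r)+o(1))$ uniformly for $r\leq2/|b|$. For $r\geq2/|b|$ we have $U_b(r)\leq U_b(2/|b|)e^{-(r-2/|b|)/2}$.
\end{enumerate}
\end{lem}

A direct computation gives
\begin{equation}\label{Qb}
\Delta Q_b-Q_b+ib\Lambda Q_b+f(Q_b)=\Psi_b:=\Big(\frac{b^2|y|^2}4-W_b\Big)Q_b .
\end{equation}
The error $\Psi_b$ is supported in $|y|\geq2/|b|-2$. We measure it by
\[
\tG_b:=\frac1{|b|}\int_{|y|\geq2/|b|-2}\jy^{20}U_b^2,\qquad\tG_0:=0 .
\]
By Lemma \ref{prof}, for every $\eta>0$ we have $\tG_b\leq\Gamma_b^{1-\eta}$ when $|b|$ is small enough.

\subsection{The geometric decomposition}

A function $v$ that is close in $H^1$ to $Q$, up to scaling, translation and phase, can be written as
\begin{equation}\label{dec}
v=\frac{e^{i\gamma}}{\lambda^{d/2}}\,w\Big(\frac{\cdot-x}\lambda\Big),\qquad w=Q_b+\eps,
\end{equation}
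with $b$ and $\eps$ small and
\begin{equation}\label{orth}
(\eps,|y|^2Q_b)=(\eps,yQ)=(\eps,i\Lambda Q_b)=(\eps,i\rho)=0 .
\end{equation}
This follows from the implicit function theorem. Indeed, the matrix pairing $\Lambda Q,\nabla Q,i|y|^2Q,iQ$ with $|y|^2Q,yQ,i\Lambda Q,i\rho$ is triangular with nonzero diagonal. The parameters are unique ($\gamma$ modulo $2\pi$) and depend continuously on $v$.

In order to allow cut-offs, we consider $v\in C(I;H^1)\cap C^1(I;H^{-1})$ solving
\[
iv_t+\Delta v+f(v)=S .
\]
We call $v$ \emph{admissible} on the interval $I$ if two conditions hold on $I$:
\begin{itemize}
\item \eqref{dec} and \eqref{orth} hold with $|b|+\|\eps\|_{H^1}\leq\alpha$;
\item the function $\tilde S=\lambda^{d/2+2}e^{-i\gamma}S(\lambda y+x)$ is supported in $|y|\geq1/\rr$ and satisfies $\|\tilde S\|_{H^{-1}}\leq1/\rr$, for a continuous $\rr(t)\in[0,\alpha]$. We take $\rr=0$ if $S=0$.
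\end{itemize}
The parameters are then $C^1$ in $t$. We introduce the time $s$ by $ds=\lambda^{-2}dt$, and we set
\begin{gather*}
\NN=\|\eps\|_\EE^2,\qquad D=|E(w)|+|P(w)|+\rr,\\
a=(a_1,a_2,a_3)=\Big(\frac{\lambda_s}\lambda+b,\ \frac{x_s}\lambda,\ \gamma_s-1\Big).
\end{gather*}

\subsection{Description of the dynamic}

\begin{lem}\label{oslem}
Let $\alpha$ be small enough. For every $0<\sigma\leq\frac1{100d}$ there are $\eta,b_*>0$ with the following property. Let $v$ be admissible on an interval $I$ with left endpoint $t_0\in I$, and suppose that
\[
0<b_0:=b(t_0)\leq b_*,\qquad\NN(t_0)\leq b_0^{40},\qquad D\leq\Gamma_b^{1-\eta}\ \text{ on }I .
\]
Normalize $s$ by $s(t_0)=s_0:=e^{\pi/b_0}$. Then on $I$
\begin{equation}\label{osconc}
|b\ln s-\pi|\leq10\sigma,\qquad\NN\leq b^{30},\qquad|b_s|+|a|\leq b^{15}.
\end{equation}
In particular $\lambda_s<0$, and $|x(t')-x(t)|\leq\lambda(t)$ for $t'\geq t$.
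\end{lem}

\begin{lem}\label{law}
Assume in addition that $s$ ranges over $[s_0,\infty)$ and that $D\leq\Gamma_b$ for large $s$. Then $T=\sup I$ is finite, $x(t)$ has a limit $x(T)$, and as $t\to T$,
\[
\frac{\lambda(t)}{\ell(t)}\to1,\qquad b(t)\ln|\ln(T-t)|\to\pi,\qquad\frac{x(t)-x(T)}{\lambda(t)}\to0 .
\]
\end{lem}

Outside Section \ref{pos}, $\eta$ and $b_*$ are the constants belonging to $\sigma=\frac1{100d}$.

\section{Description of initial data and dynamic: multi-soliton model}\label{ms}

\subsection{Description of the initial data}

Fix $\varphi\in H^1$ and a constant $\alpha_1\ll\alpha$ depending only on $d$. After rescaling $\varphi$ and the given points together, we may assume that
\begin{equation}\label{norm}
|x_{i,\infty}-x_{j,\infty}|\geq100\ \ (i\neq j),\qquad\|\varphi\|_{L^2(B)}\leq\alpha_1\ \text{ for all balls $B$ of radius }10 .
\end{equation}
Let $b_0>0$ be small and let $\lambda_0=\exp(-e^{\pi/b_0})$. The initial data are
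\begin{equation}\label{data}
u_0=\varphi+\sum_{j=1}^m\frac1{\lambda_{j,0}^{d/2}}Q_{b_0}\Big(\frac{\cdot-z_j}{\lambda_{j,0}}\Big),\qquad\lambda_{j,0}=e^{r_{j,0}}\lambda_0 .
\end{equation}
Here $r_{1,0}=0$, and the free parameters range over the box
\[
\mathcal K:\qquad r_{2,0},\dots,r_{m,0}\in[-1,1],\qquad z_j-x_{j,\infty}\in\Big[-\frac1{10d},\frac1{10d}\Big]^d .
\]
In this model constants may depend on $m$ and $\|\varphi\|_{H^1}$, but not on $b_0$.

\subsection{Description of the dynamic}

Let $0\leq\chi\leq1$ be smooth, equal to $1$ for $|x|\leq2$ and to $0$ for $|x|\geq3$. Put $\chi_j=\chi(\cdot-x_{j,\infty})$ and $v_j=\chi_ju$. We decompose each $v_j$ as in \eqref{dec}--\eqref{orth}, take $\rr_j=\lambda_j$, and mark the associated quantities with the index $j$. We also set
\[
r_j(t)=\ln\frac{\lambda_j(t)}{\lambda_1(t)},\qquad\tilde\Xi=u-\sum_{j=1}^m\frac{e^{i\gamma_j}}{\lambda_j^{d/2}}Q_{b_j}\Big(\frac{\cdot-x_j}{\lambda_j}\Big).
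\]

\begin{lem}\label{mslem}
Let $b_0$ be small enough, and let $u$ have the data \eqref{data}. As long as $u$ exists and $\max_j|r_j|<3$, every $v_j$ is admissible and satisfies the hypotheses of Lemma \ref{oslem} with $t_0=0$. During this time
\begin{equation}\label{msconc}
\frac12\leq\frac{b_j}{b_1}\leq2,\qquad\lambda_1\leq e^{-\sqrt{s_1}},\qquad D_j\lesssim\lambda_0^{-2}\lambda_1^c,\qquad\lambda_1\|\nabla\tilde\Xi\|_2\lesssim b_1^{15}.
\end{equation}
Moreover $|r_j(0)-r_{j,0}|+|x_j(t)-z_j|\lesssim\lambda_0^{1/3}$.
\end{lem}

\section{Proof of Theorem \ref{spec}: the linearized operator}\label{pspec}

\subsection{A pointwise bound for the ground state}

\begin{lem}\label{Qbound}
Let $\kappa=(V(0)-1)/d$. Then $1\leq\kappa\leq2+\frac3d$ and
\[
V(y)\leq V(0)\big(1+\kappa|y|^2/d\big)^{-2}.
\]
\end{lem}

\begin{proof}
Regard $n=Q^{-2/d}=V^{-1/2}$ as a function of $\tau=r^2$. Put $k=d\,n'/n=-Q_r/(rQ)$. Then $k>0$ for $\tau>0$, and $k(0)=\kappa$. The equation for $Q$ reads
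\[
4\tau nn''+2d\,nn'-(2d+4)\tau n'^2=\tfrac2d(1-n^2).
\]
Differentiating it, we find that $Y=\tau^{d/2+1}n^{-d-1}n''$ satisfies
\[
Y'=d^{-2}\tau^{d/2}Q^2\,k(k-1).
\]
Also $Y$ vanishes at $0$ and, by the decay of $Q$, at $\infty$. Consider a maximal interval on which $Y<0$. There $n''<0$, so $k$ is decreasing, and $Y'$ can change sign only from $+$ to $-$. This is impossible for a negative function vanishing at both ends. Hence $Y\geq0$, that is, $n$ is convex. Since $Y\geq0$ near $0$, we also get $\kappa\geq1$.

Convexity gives $n\geq n(0)(1+\kappa\tau/d)$, which is the bound on $V$. It also gives $n-\tau n'\leq n(0)$. With $\theta=\tau k=-rQ_r/Q$, this means $V^{1/2}\geq V(0)^{1/2}(1-\theta/d)$. We have $\int\theta Q^2=\frac d2\int Q^2$, and $\int VQ^2=\frac{d+2}2\int Q^2$ by the Pohozaev identities. Integrating against $Q^2$ and using Cauchy--Schwarz, we get $V(0)\leq2d+4$.
\end{proof}

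\subsection{Comparison with the sphere}

For real $g,h\in\EE$ with $g-h\in L^2$, let
\[
\HH(g,h)=\int|\nabla g|^2+|\nabla h|^2-pVg^2-Vh^2+(g-h)^2 .
\]

\begin{lem}\label{index}
The form $\HH$ is positive definite on a subspace of codimension at most $d+2$.
\end{lem}

\begin{proof}
We use stereographic projection, as in the study of sharp Sobolev inequalities \cite{Lieb}. Let $\mu=\sqrt{\kappa/d}$ and $J=2\mu/(1+\mu^2|y|^2)$. The metric $J^2dy^2$ is that of the unit sphere $S^d$, and $J=\mu(1+X)$, where $X$ is the height on $S^d$. Write $g=J^{(d-2)/2}G$, and let $G_j$ be the component of $G$ on the spherical harmonics of degree $j$. Then
\[
\int J^2g^2=\int_{S^d}G^2,\qquad\int|\nabla g|^2=\sum_{j\geq0}e_j\int_{S^d}G_j^2,\qquad e_j=\Big(j+\frac d2\Big)\Big(j+\frac d2-1\Big).
\]
This holds for $g\in C_c^\infty$, hence on $\EE$. Define $H$ and $H_j$ from $h$ in the same way. Put $\nu=d/(4\kappa)$ and $c_*=d^2/4+\nu$. Lemma \ref{Qbound} says that $V\leq c_*J^2$, so
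\[
\HH(g,h)\geq\sum_j\int_{S^d}\big((e_j-pc_*)G_j^2+(e_j-c_*)H_j^2\big)+4\nu\int_{S^d}\frac{(G-H)^2}{(1+X)^2}.
\]
Since $d/2=2\kappa\nu$, the first coefficients are
\begin{align*}
e_0-pc_*&=-(6\kappa+p)\nu,& e_0-c_*&=-(2\kappa+1)\nu,\\
e_1-pc_*&=-(2\kappa+p)\nu,& e_1-c_*&=(2\kappa-1)\nu>0 .
\end{align*}
Those with $j\geq2$ are positive, because $e_2-pc_*=\frac{d+4}2-\frac{d+4}{4\kappa}>0$.

Normalize $S^d$ to have measure one. Then $\int X^2=\frac1{d+1}$ and
\[
q:=\int(1-X^2)^2=\frac{d(d+2)}{(d+1)(d+3)} .
\]
Let $g_0,g_1$ and $h_0,h_1$ be the coefficients of $G$ and $H$ on the unit vectors $1$ and $\sqrt{d+1}\,X$. By Cauchy--Schwarz,
\[
q\int\frac{(G-H)^2}{(1+X)^2}\geq\Big(\int(G-H)(1-X)\Big)^2=\Big(g_0-h_0-\frac{g_1-h_1}{\sqrt{d+1}}\Big)^2 .
\]
We impose the $d$ conditions $G_1\in\R X$. It remains to find a plane in $\R^4$ on which the form
\[
-(6\kappa+p)g_0^2-(2\kappa+p)g_1^2-(2\kappa+1)h_0^2+(2\kappa-1)h_1^2+\frac4q\Big(g_0-h_0-\frac{g_1-h_1}{\sqrt{d+1}}\Big)^2
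\]
is positive definite. This form has a positive eigenvalue, so it has at least two if its determinant is positive. By the determinant formula for a rank one perturbation, the determinant is positive if and only if
\begin{equation}\label{num}
\frac q4+\frac1{d+1}\Big(\frac1{2\kappa-1}-\frac1{2\kappa+p}\Big)<\frac1{2\kappa+1}+\frac1{6\kappa+p}.
\end{equation}

For $d=1$ we have $V=3\cosh^{-2}(2y)$ and $\kappa=2$. Then \eqref{num} reads $\frac3{32}+\frac19<\frac15+\frac1{17}$, which is true. For $d\geq2$ we have $p\leq3$. With $z=2\kappa+1\in[3,5+\frac6d]$, it is enough to show that
\[
\frac{qz}4+\frac{4z}{(d+1)(z^2-4)}<\frac43 .
\]
The left side is convex in $z$, so we check the endpoints. At $z=3$, using $q\leq\frac d{d+1}$, it is at most $\frac{15d+48}{20(d+1)}\leq\frac{13}{10}$. At $z=5+\frac6d$, using $\frac{4z}{z^2-4}\leq\frac5z\leq\frac d{d+1}$, it is at most
\[
\frac54+\frac{5d-3}{4(d+1)^2(d+3)}<\frac43 .\qedhere
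\]
\end{proof}

\subsection{The case $0<\omega\leq1$}

Let $(g,h)\neq0$ solve the system. Then
\[
(-\Delta+1+\omega)(g-h)=V(pg-h),\qquad(-\Delta+1-\omega)(g+h)=V(pg+h).
\]
The first equation gives $g-h\in H^1$. If $\omega=1$, we test the two equations with $g-h$ and $g+h$ and add them, which gives $\HH(g,h)=0$. If $\omega<1$, then $g,h\in H^1$ and $\omega(g,h)=(L_-h,h)\geq0$. Hence $\HH(g,h)=2(\omega-1)(g,h)\leq0$.

By the system, \eqref{W} and \eqref{alg},
\begin{equation}\label{three}
(g,Q)=(h,\Lambda Q)=(h,\partial_jQ)=0 .
\end{equation}
Consider the $d+2$ pairs $(0,Q)$, $(\Lambda Q,0)$, $(\partial_jQ,0)$. The bilinear form of $\HH$, evaluated on these and on any pair $(g,h)$, equals $-(g,Q)$, $-2(g,Q)-(h,\Lambda Q)$ and $-(h,\partial_jQ)$ respectively. The $d+2$ pairs satisfy \eqref{three} as well. Thus $\HH\leq0$ on the span of these pairs and our solution.

The map $(g,h)\mapsto(L_-h,L_+g)$ is nilpotent on the span of the $d+2$ pairs, while our solution is an eigenvector with eigenvalue $\omega\neq0$. So $\HH\leq0$ on a space of dimension $d+3$. This contradicts Lemma \ref{index}.

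\subsection{The case $\omega>1$}

We may assume that $g$ and $h$ are radial functions times one spherical harmonic (even or odd functions if $d=1$). We use the same letters for the radial factors. The functions $r^{(d-1)/2}(g\pm h)$ solve a constant coefficient system perturbed by $O(r^{-2})$. Its exponents are $\pm i\sqrt{\omega-1}$ and $\pm\beta$, where $\beta=\sqrt{\omega+1}>1$. By Levinson's theorem \cite[Ch.~3, Thm.~8.1]{CL}, an integrable perturbation of a constant system with distinct exponents has a basis of solutions with the unperturbed asymptotics. Since $\nabla g,\nabla h\in L^2$, only the exponent $-\beta$ can occur. After multiplying a nonzero solution by a constant, we have as $r\to\infty$
\[
g=(1+o(1))r^{-\frac{d-1}2}e^{-\beta r},\qquad h/g\to-1,\qquad g_r/g\to-\beta,\qquad h_r/h\to-\beta .
\]

Suppose first that the harmonic is not constant. Let $(r_0,\infty)$ be the largest interval on which $g>0>h$, and let $\tilde g,\tilde h$ be the solutions multiplied by $1_{r>r_0}$. If $r_0=0$ or $h(r_0)=0$, then $\tilde h\in H^1$ and $(L_-\tilde h,\tilde h)=\omega(\tilde g,\tilde h)<0$. Otherwise $g(r_0)=0$, so $\tilde g\in H^1$, $\tilde g\perp Q$ and $(L_+\tilde g,\tilde g)<0$. Both cases contradict \eqref{W}.

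In the radial case let $\xi=r^{-1}(h/Q)_r$. This is a smooth radial function, so $\xi_r(0)=0$. The equation $L_-h=\omega g$ becomes
\[
\omega g=-Q^{-1}\operatorname{div}(Q^2\xi y)=-Qr\xi_r-2\xi\Lambda Q .
\]
Hence $r\xi=(\beta-1+o(1))g/Q$ and $r\xi_r=-((\beta-1)^2+o(1))g/Q$ at infinity. Let $r_0\geq0$ be the largest zero of $\xi_r$. Then $0<\xi<\xi(r_0)$ for $r>r_0$. Put $\tilde\xi=(\xi-\xi(r_0))1_{r>r_0}$ and
\[
\tilde g=-Q^{-1}\operatorname{div}(Q^2\tilde\xi y)=\big(\omega g+2\xi(r_0)\Lambda Q\big)1_{r>r_0}.
\]
This function vanishes at $r_0$, lies in $H^1$, and is orthogonal to $Q$. For $r>r_0$ it satisfies $L_+\tilde g=\omega^2h-4\xi(r_0)Q$. Therefore
\[
(L_+\tilde g,\tilde g)=\omega^2(h,\tilde g)=\omega^2\int Q^2|y|^2\xi\tilde\xi<0,
\]
which again contradicts \eqref{W}. Theorem \ref{spec} is proved.

\subsection{A local decay estimate}

Let $\AAA\eps=L_-\eps_2-iL_+\eps_1$ be the generator of the linearized flow. We use Theorem \ref{spec} only through the next lemma.

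\begin{lem}\label{obs}
For every $\delta>0$ there are $R$ and $C$ with the following property. If $\eps\in C([s',s''];H^1)\cap C^1([s',s''];H^{-1}_{loc})$ and $(\eps,yQ)=(\eps,i\rho)=0$, then
\[
\int_{s'}^{s''}\|\eps\|_*^2\leq\int_{s'}^{s''}\Big(\delta\|\nabla\eps\|_2^2+C\|\eps_s-\AAA\eps\|_{H^{-1}(B_R)}^2\Big)+C\|\eps(s')\|_\EE^2+C\|\eps(s'')\|_\EE^2 .
\]
\end{lem}

\begin{proof}
Extend $\eps$ to $s\in\R$ by interpolating linearly to $0$ on $[s'-1,s']$ and on $[s'',s''+1]$. This accounts for the last two terms. Take the Fourier transform in $s$, and set $g=\hat\eps_1$, $h=-i\hat\eps_2$. By Plancherel it suffices to find $R$ such that
\[
\|(g,h)\|_*^2\leq\delta\|\nabla(g,h)\|_2^2+R\,\|(L_+g-\omega h,\,L_-h-\omega g)\|_{H^{-1}(B_R)}^2
\]
for all $\omega\in\R$ and all complex $g,h\in\EE$ with $\int gyQ=\int h\rho=0$.

Suppose this fails for each $R=n$, with $\omega_n$ and $\|(g_n,h_n)\|_*=1$. The sequence is bounded in $\EE$. Hardy's inequality $\|\jy^{-3/2}g\|_2\lesssim\|g\|_\EE$ and Rellich's theorem give a subsequence converging in $\|\cdot\|_*$ to a nonzero pair $(g,h)\in\EE^2$. As $\omega_n(g_n,h_n)$ is bounded in $H^{-1}_{loc}$, we may assume $\omega_n\to\omega\in\R$. Then $L_+g=\omega h$ and $L_-h=\omega g$. Theorem \ref{spec}, applied to the real and imaginary parts of $(g,\pm h)$, forces $\omega=0$. But then $g,h\in H^1$, and \eqref{W} together with the orthogonality conditions gives $g=h=0$.
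\end{proof}

\section{Proof of Lemmas \ref{oslem} and \ref{law}: one soliton model}\label{pos}

Throughout this section $v$ is admissible. With $\MM=ia_1\Lambda+ia_2\cdot\nabla+a_3$, its equation becomes
\begin{equation}\label{weq}
iw_s+\Delta w-w+ib\Lambda w+f(w)=\MM w+\tilde S .
\end{equation}
Let $f'$ be the real differential of $f$. Let $\LL_b=\Delta-1+ib\Lambda+f'(Q_b)$, which is symmetric for $(\cdot,\cdot)$, and let $\NL=f(Q_b+\eps)-f(Q_b)-f'(Q_b)\eps$. Subtracting \eqref{Qb} gives
\begin{equation}\label{eeq}
i\eps_s+\LL_b\eps+\NL=-ib_s\partial_bQ_b+\MM(Q_b+\eps)-\Psi_b+\tilde S .
\end{equation}

\subsection{Modulation estimates and estimates by the conservation laws}

\begin{lem}\label{mod}
We have
\begin{gather}
2(\eps,Q_b)=\|\nabla\eps\|_2^2-\int V(p\eps_1^2+\eps_2^2)-2E(w)+O\big(\delta(\alpha)\NN+\tG_b\big),\label{en}\\
|a|+|b_s|\lesssim\delta(\alpha)\NN^{1/2}+\tG_b^{1/2}+D,\label{m1}\\
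\tfrac14\|yQ\|_2^2\,b_s=\NN-2E(w)+O\big(\|\eps\|_*^2+\delta(\alpha)(\NN+D)+\tG_b+\rr\big),\label{m2}\\
|a_1|+|b_s|\lesssim\NN+\tG_b+D .\label{m3}
\end{gather}
\end{lem}

\begin{proof}
\emph{Error terms.} Since $f$ is $C^1$ and homogeneous, $|\NL|\leq\delta U_b^{p-1}|\eps|+C_\delta|\eps|^p$ for each $\delta>0$. By Sobolev, $\|\jy^{-2}\eps\|_{p+1}\lesssim\NN^{1/2}$. Hence
\begin{equation}\label{nl1}
\|\jy^{-10}\NL\|_{(p+1)/p}\leq\delta(\alpha)\NN^{1/2}.
\end{equation}
Moreover $|\NL|\lesssim U_b^{p-2}|\eps|^2$ where $|\eps|\leq U_b/2$, and $|\NL|\lesssim|\eps|^p$ elsewhere. So $U_b|\NL|\lesssim U_b^{p-1}|\eps|^2+1_{p>2}U_b|\eps|^p$, and
\begin{equation}\label{nl2}
\int\jy^2U_b|\NL|\lesssim\|\eps\|_*^2+\delta(\alpha)\NN .
\end{equation}
The pairings of $\eps$ with $\Psi_b$, $\Lambda\Psi_b$ and $i|y|^2\Psi_b$ are $O(|b|\NN+\tG_b)$. The pairing of $\tilde S$ with each test function below is $O(\rr)$.

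\emph{Energy and momentum.} Pairing \eqref{Qb} with $\Lambda Q_b$ gives $|E(Q_b)|\lesssim\tG_b$. Now expand $E(Q_b+\eps)$. By \eqref{Qb} and \eqref{orth}, the linear term is $-(\eps,Q_b+\Psi_b)$. The remainder after the quadratic terms is at most $\int\delta U_b^{p-1}|\eps|^2+C_\delta|\eps|^{p+1}$, and $\int|\eps|^{p+1}\lesssim\alpha^{p-1}\|\nabla\eps\|_2^2$ by Gagliardo--Nirenberg. Finally $\jy^4|f'(Q_b)-f'(Q)|\leq\delta(\alpha)$. This proves \eqref{en}. Expanding the momentum in the same way gives $|(\eps,i\nabla Q)|\lesssim\delta(\alpha)\NN^{1/2}+D$.

\emph{Proof of \eqref{m1}.} Differentiate \eqref{orth} and use \eqref{eeq}. We get a linear system for $(a,b_s)$ whose matrix is $\delta(\alpha)$-close to a fixed invertible one. By \eqref{nl1}, its right side consists of acceptable errors and the pairings of $\AAA\eps$ with $|y|^2Q$, $yQ$, $i\Lambda Q$, $i\rho$. By \eqref{alg} these pairings are
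\[
-4(\eps,i\Lambda Q),\qquad-2(\eps,i\nabla Q),\qquad2(\eps,Q),\qquad-(\eps,|y|^2Q).
\]
The first and last are acceptable by \eqref{orth}. The other two are acceptable by the momentum and energy expansions.

\emph{Proof of \eqref{m2} and \eqref{m3}.} Commuting \eqref{Qb} with $\Lambda$ and with $i|y|^2$ gives
\begin{align*}
\LL_b\Lambda Q_b&=2Q_b-2ib\Lambda Q_b+(2+\Lambda)\Psi_b,\\
\LL_b(i|y|^2Q_b)&=4i\Lambda Q_b-2b|y|^2Q_b+i|y|^2\Psi_b .
\end{align*}
Pair \eqref{eeq} with $\Lambda Q_b$. We have $(\MM Q_b,\Lambda Q_b)=0$ and $(i\eps_s,\Lambda Q_b)=b_s(\eps,i\Lambda\partial_bQ_b)$. Since $|\Lambda Q_b|\lesssim\jy^2U_b$, \eqref{nl2} applies, and we get
\[
\big(\tfrac14\|yQ\|_2^2+O(\delta(\alpha))\big)b_s=2(\eps,Q_b)+O\big(\|\eps\|_*^2+|a|\|\eps\|_*+\delta(\alpha)\NN+\tG_b+\rr\big).
\]
With \eqref{en} and \eqref{m1} this gives \eqref{m2}, and hence the bound on $b_s$ in \eqref{m3}. Next pair \eqref{eeq} with $i|y|^2Q_b$. The term $\MM Q_b$ contributes $-a_1\|yQ_b\|_2^2$. By \eqref{orth}, the term $\LL_b\eps$ contributes only $(\eps,i|y|^2\Psi_b)$. All other terms are $O(|b_s|+\NN+\tG_b+D)$.
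\end{proof}

\subsection{The virial estimate integrated in time}

\begin{lem}\label{vir}
For $s'\leq s''$,
\begin{equation}\label{V}
b(s'')-b(s')\geq\int_{s'}^{s''}\big(c\NN-CD-C\tG_b\big)\,ds-C\NN(s')-C\NN(s'').
\end{equation}
If $S=0$, $P(v)=0$ and $E(v)<0$, then $-CD$ may be replaced by $+cD$.
\end{lem}

\begin{proof}
By \eqref{m2}, $b_s\geq c\NN-C_1\|\eps\|_*^2-CD-C\tG_b$. In the second case $E(w)=-D$, so $-CD$ becomes $+cD$. Apply Lemma \ref{obs} with $\delta=c/(4C_1)$. This fixes $R$ independently of $\alpha$. For small $\alpha$, \eqref{eeq}, \eqref{nl1} and \eqref{m1} give
\[
\|\eps_s-\AAA\eps\|_{H^{-1}(B_R)}^2\lesssim\delta(\alpha)(\NN+D)+\tG_b .
\]
The claim follows by integration in $s$.
\end{proof}

\subsection{The mass flux}

Fix a smooth radial nonincreasing $\phi$, equal to $1$ for $|y|\leq1$ and to $0$ for $|y|\geq4$, with $\phi_r<0$ on $[2,3]$. For a constant $A$, put $\phi_A=\phi(\cdot/A)$ and
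\[
M_A=\int\phi_A|w|^2,\qquad\Phi_A=\int|y\cdot\nabla\phi_A|\,|w|^2 .
\]

\begin{lem}\label{flux}
Suppose that $b>0$, $|a|\leq b/10$ and $b^{-2}\leq4A<1/\rr$. Then
\begin{gather}
\frac{dM_A}{ds}\leq-\frac b2\Phi_A+\frac{C(\NN+\tG_b)}{bA^2},\label{f1}\\
c\NN-C(\tG_b+D)\leq M_A-M(Q_b)\leq C(A^4\NN+\tG_b+D).\label{f2}
\end{gather}
\end{lem}

\begin{proof}
Since $\tilde S=0$ on the support of $\phi_A$, \eqref{weq} gives
\[
\frac{dM_A}{ds}=-(b-a_1)\Phi_A-\int a_2\cdot\nabla\phi_A|w|^2-2(w\nabla\phi_A,i\nabla w).
\]
The second term is at most $|a_2|\Phi_A$. The third is $O(A^{-1}\Phi_A^{1/2}(\NN+\tG_b)^{1/2})$. This proves \eqref{f1}.

By \eqref{en}, $M_A-M(Q_b)=\mathcal Q_A(\eps)+O(\delta(\alpha)\NN+\tG_b+D)$, where
\[
\mathcal Q_A(\eps)=\int|\nabla\eps|^2+\phi_A|\eps|^2-V(p\eps_1^2+\eps_2^2).
\]
The upper bound in \eqref{f2} follows. For the lower bound, by \eqref{orth} and \eqref{en}, it is enough to show that for large $A$
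\[
\mathcal Q_A(\eps)\geq c\|\eps\|_\EE^2-C\sum_Z(\eps,Z)^2,\qquad Z\in\{Q,\,y_jQ,\,|y|^2Q,\,i\rho\}.
\]
If this fails, there are $A_n\to\infty$ and $\eps^n$ with $\|\eps^n\|_\EE=1$, $(\eps^n,Z)\to0$ and $\limsup\mathcal Q_{A_n}(\eps^n)\leq0$. A subsequence converges in $\|\cdot\|_*$ to some $\eps$ orthogonal to all the $Z$. By lower semicontinuity, $\eps\in H^1$ and $(L_+\eps_1,\eps_1)+(L_-\eps_2,\eps_2)\leq0$. By \eqref{W}, $\eps_2\in\R Q$ and $L_+\eps_1\in\R Q$, so $\eps_1$ is a combination of $\Lambda Q$ and the $\partial_jQ$. Orthogonality gives $\eps=0$. But then $\mathcal Q_{A_n}(\eps^n)\geq1-o(1)$, a contradiction.
\end{proof}

From now on $\alpha$ is fixed.

\subsection{Proof of Lemma \ref{oslem}}

Set
\[
\sigma'=\frac\sigma{10},\qquad\vartheta=\frac{\Theta(2)-\Theta(2-\sigma')}\pi\in(0,\sigma'),\qquad\eta=\frac\vartheta{10},
\]
and take $b_*$ small depending on $\sigma$. We work on the largest initial interval on which $b\leq2b_0$. Steps 1 and 3 give $b\leq\frac32b_0$ there, so it is all of $I$.

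\emph{Step 1: decay of $\eps$.} Suppose that at some time $\bar s$ we have $\bar b=b(\bar s)>0$ and $\NN(\bar s)\leq\bar b^{40}$. Let $A=\bar b^{-2}$ and $L=\bar b^{-20}$. Consider the largest initial part of $[\bar s,\bar s+L]$ on which $\NN\leq\bar b^{31}$ and $|b-\bar b|\leq\bar b^{10}$. There $\Gamma_b/\Gamma_{\bar b}\in[\frac12,2]$, and Lemma \ref{flux} applies by \eqref{m1}.

Take $s'\leq s''$ in this interval. By Lemma \ref{prof}, the increment of $M(Q_b)$ is the increment of $b$ times a factor comparable to $\bar b$. Integrate \eqref{f1}, use \eqref{f2} at both ends, and bound the increment of $b$ from below by \eqref{V}. Since $1/(bA^2)\sim\bar b^3\ll\bar b$, we obtain
\begin{equation}\label{key}
\NN(s'')+\bar b\int_{s'}^{s''}\NN\lesssim\bar b^{-8}\NN(s')+L\Gamma_{\bar b}^{1-\eta}.
\end{equation}
Taking $s'=\bar s$ gives $\NN\lesssim\bar b^{32}$. Then $|b-\bar b|\lesssim\bar b^{12}$ by \eqref{m3}, and $|a|\lesssim\bar b^{16}$ by \eqref{m1}. So these bounds hold on $[\bar s,\bar s+L]$, as far as it lies in our time interval.

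The integral term in \eqref{key} provides a time $s'\in[\bar s,\bar s+L]$ with $\NN(s')\lesssim\bar b^{11}\NN(\bar s)+\bar b^{-1}\Gamma_{\bar b}^{1-\eta}$. Applying \eqref{key} once more from that time, we get
\[
\NN(\bar s+L)\leq\tfrac18\big(\NN(\bar s)+\Gamma_{\bar b}^{1-2\eta}\big).
\]
We can therefore iterate, starting from $s_0$. This proves $b>0$ and the last two bounds in \eqref{osconc}.

At each step the ratio $X=\NN/\Gamma_b^{1-2\eta}$ is replaced by at most $(X+1)/4$. Initially $X\leq e^{\pi/b_0}$, so $X\leq1$ at all endpoints from step $\lceil3/b_0\rceil$ on. Let $s_0'$ be the time of that step. Then $s_0'-s_0\lesssim b_0^{-21}$ and $|b-b_0|\lesssim b_0^{11}$ on $[s_0,s_0']$, so \eqref{osconc} holds there. For $s\geq s_0'$, \eqref{key} and Lemma \ref{mod} give
\begin{equation}\label{late}
\NN\leq\Gamma_b^{1-3\eta},\qquad|b_s|\lesssim\Gamma_b^{1-3\eta},\qquad|a|\leq\Gamma_b^{1/3}.
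\end{equation}
Hence $\frac d{ds}\Gamma_b^{-(1-4\eta)}\leq1$. It follows that $\Gamma_b^{-(1-4\eta)}\leq s$, that is, $b\ln s\geq(1-4\eta)\pi$.

\emph{Step 2: a lower bound for the flux.} Let $\bar s\geq s_0'$, $\bar b=b(\bar s)$ and $\Gamma=\Gamma_{\bar b}$. We now take $A=\Gamma^{-\sigma}$ and $L=A^{10}$. By \eqref{late}, $|b-\bar b|\leq\Gamma^{1/3}$ on $[\bar s,\bar s+L]$. If this window lies in our time interval, we claim that
\begin{equation}\label{lower}
\int_{\bar s}^{\bar s+L}\Phi_A\,ds\gtrsim L\Gamma A^{-6/5}.
\end{equation}

Let $R=(2-\sigma')/\bar b$. Let $z(r)$ vanish for $r\leq R$ and solve
\[
\Delta z-z+\tfrac14\bar b^2r^2z=0\ \text{ for }r>R,\qquad z(R)=0,\quad z_r(R+)=1 .
\]
Then $\xi=r^{(d-1)/2}z$ solves $\xi''+q\xi=0$, with $q=\frac14\bar b^2r^2-1-\frac{(d-1)(d-3)}{4r^2}$. Between $R$ and $(2+\sigma')/\bar b$ we have $|q|\leq1$, so $|(\xi,\xi')|$ grows at most by the factor $e^{2\sigma'/\bar b}=A^{1/(5\pi)}$. Further out $q\geq\sigma'/2$ and $q'>0$, so $\xi^2+\xi'^2/q$ is nonincreasing. Thus $|\xi|+|\xi'|/r\leq A^{1/10}$.

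Our test function is $Z=e^{-i\bar br^2/4}z(r)\zeta(r/A-2)$. It is supported in $\Omega=\{R\leq|y|\leq3A\}$, and $\|Z\|_{H^1}+\|\Lambda Z\|_2\leq A^3$. It satisfies
\[
(\Delta-1+i\bar b\Lambda)Z=e^{-i\bar bR^2/4}\delta_{\{|y|=R\}}+Z_1,
\]
where $Z_1$ is supported in $2A\leq|y|\leq3A$ and $\|Z_1\|_2^2\lesssim A^{6/5}$. Pairing \eqref{weq} with $Z$ gives
\begin{equation}\label{test}
\begin{aligned}
&\Re\int_{|y|=R}we^{i\bar bR^2/4}+(w,Z_1)\\
&\qquad=-\frac d{ds}(iw,Z)-(f(w),Z)+\big(w,\MM Z-i(b-\bar b)\Lambda Z\big).
\end{aligned}
\end{equation}

By Lemma \ref{prof}, $U_b(R)=\Gamma^{1/2-\vartheta+o(1)}$, and the phase $(\bar b-b)R^2/4$ is small. By the trace theorem and \eqref{late}, $\eps$ contributes $O(R^C\Gamma^{1/2-3\eta/2})$ to the integral over the sphere. Since $3\eta/2<\vartheta$, the first term of \eqref{test} is at least $\Gamma^{1/2}$.

For the same reasons $\|w\|_{L^2(\Omega)}+\|w\|_{L^{p+1}(\Omega)}\leq A^3\Gamma^{1/2}$. So the average over the window of the right side of \eqref{test} is
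\[
O\big(L^{-1}A^6\Gamma^{1/2}+A^{18}\Gamma^{1/2+2/d}+A^6\Gamma^{5/6}\big)=o(\Gamma^{1/2}),
\]
because $\sigma\leq\frac1{100d}$. Hence the average of $|(w,Z_1)|$ is at least $\frac12\Gamma^{1/2}$. As $(w,Z_1)^2\lesssim A^{6/5}\Phi_A$, \eqref{lower} follows.

\emph{Step 3: the upper bound for $b$.} Integrate \eqref{f1} over the window, and use \eqref{f2}, \eqref{late} and \eqref{lower}. The increment of $M(Q_b)$ is at most
\[
-c\bar bL\Gamma A^{-6/5}+C\big(L\bar b^{-1}A^{-2}+A^4\big)\Gamma^{1-3\eta}.
\]
Since $\Gamma^{-3\eta}\leq A^{1/10}$, the first term dominates, and $b(\bar s+L)\leq\bar b-L\Gamma^{1+2\sigma}$. So $\Gamma_b^{-(1+2\sigma)}$ increases by at least $L$ over the window.

Cover the times $s\geq s_0'$ by consecutive windows. At their left endpoints we get $b\leq b(s_0')$ and $\Gamma_b^{-(1+2\sigma)}\geq s$. Inside a window, complete or not, $\Gamma_b\sim\Gamma$ and $L\leq\Gamma^{-1}$. Hence $\Gamma_b^{-(1+3\sigma)}\geq s$ at all these times, that is, $b\ln s\leq(1+3\sigma)\pi$. This proves \eqref{osconc}.

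Finally, \eqref{osconc} gives
\begin{equation}\label{xs}
-\lambda_s/\lambda=b\,(1+O(b^{14})),\qquad|x_s|\leq-2b^{14}\lambda_s,
\end{equation}
and the last assertion of the lemma follows. \qed

\subsection{Proof of Lemma \ref{law}}

We have $b\to0$, and $\NN\leq b^{40}$ for large $s$ by \eqref{late}. So for any smaller $\sigma$ we can apply Lemma \ref{oslem} from a late time. This only shifts $s$ by a constant, and therefore $b\ln s\to\pi$. By \eqref{xs}, $|\ln\lambda|=(\pi+o(1))s/\ln s$. Moreover $(\lambda^2/b)_s=-(2+o(1))\lambda^2$, so
\[
T-t=\int_s^\infty\lambda^2=(1+o(1))\frac{\lambda^2}{2b}.
\]
Thus $\ln|\ln(T-t)|=(1+o(1))\ln s=(\pi+o(1))/b$, and $\lambda/\ell\to1$. The claim on $x(t)$ follows by integrating \eqref{xs}. \qed

\section{Proof of Lemma \ref{mslem}: multi-soliton model}\label{pms}

\subsection{Local energy on a unit time interval}

For a smooth $0\leq\psi\leq1$ let
\[
E_\psi(u)=\int\psi\Big(\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}\Big).
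\]
The first estimate below is a nonlinear smoothing estimate in the spirit of Bourgain \cite{Bou}.

\begin{lem}\label{unit}
Let $u$ solve \eqref{nls} on $[0,t_1]$, $t_1\leq1$, with $\|u(t)\|_{H^1}\leq B$. There is $c=c(d)>0$ such that for $N\geq1$ and $t\leq t_1$,
\begin{gather}
\|\Pi_{>N}\nabla u(t)\|_2\leq\|\Pi_{>N}\nabla u(0)\|_2+C_BN^{-c},\label{u1}\\
|E_\psi(u(t))-E_\psi(u(0))|\leq C_B\Big(N\|\nabla\psi\|_\infty+\sup_{[0,t_1]}\|\Pi_{>N}\nabla u\|_2^c\Big).\label{u2}
\end{gather}
\end{lem}

\begin{proof}
By the local theory, $u$ and $\nabla u$ are bounded in the Strichartz spaces, among them $L^{p+1}_{t,x}$. By Duhamel's formula and duality, \eqref{u1} reduces to
\[
\iint|u|^{p-1}|\nabla u||z|\lesssim N^{-c},\qquad z=e^{it\Delta}\Pi_{>N}z_0,\quad\|z_0\|_2=1 .
\]
Split $[0,t_1]$ into $K$ equal intervals. On each, let $g$ be the value of $\Pi_{\leq K}u$ at the left endpoint. Since $u$ is bounded in $H^1$ and $u_t$ in $H^{-1}$, interpolation gives $\|u-g\|_{L^{p+1}_{t,x}}\lesssim K^{-c}$. By H\"older's inequality, we may bound the integral by a multiple of the one with $|g|^{p-1}$ in place of $|u|^{p-1}$, plus $O(K^{-c})$.

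The region $|g|\leq1/K$ contributes $O(K^{1-p})$. We have $\|g\|_2\lesssim1$ and $|g|+|\nabla g|\lesssim K^d$, so the remaining region is covered in space by $O(K^C)$ unit balls. On a unit ball $B_1$, the local smoothing estimate \cite{CS} gives $\|z\|_{L^2([0,1]\times B_1)}\lesssim N^{-1/2}$. The total is $O(K^{-c}+K^CN^{-1/2})$, and we choose $K$ to be a small power of $N$.

For \eqref{u2} we may assume, by approximation, that $u$ is an $H^2$ solution. Write $u_h=\Pi_{>N}u$ and $u_l=u-u_h$. Then
\begin{align*}
\frac d{dt}\Big(E_\psi(u)-\frac12\int\psi|\nabla u_h|^2\Big)={}&-(\nabla\psi\cdot\nabla u,\,i\Delta u_l+if(u))-(\nabla\psi\cdot\nabla u_l,\,i\Delta u_h)\\
&-(\psi\nabla u_h,\,i\Pi_{>N}\nabla f(u)).
\end{align*}
The first term has time integral $O(N\|\nabla\psi\|_\infty)$. For the second, we may first replace $\psi$ by a mollification at unit scale. This changes $E_\psi$ by $O(\|\nabla\psi\|_\infty)$, and it bounds the second derivatives by a multiple of the original $\|\nabla\psi\|_\infty$. One integration by parts then bounds the second term by $O(N\|\nabla\psi\|_\infty)$. The third term has time integral $O(\|\nabla u_h\|_{L^{p+1}_{t,x}})$. We interpolate this norm between $L^\infty_tL^2_x$ and a Strichartz norm with time exponent below $p+1$, and \eqref{u2} follows.
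\end{proof}

We also need the localized Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\int\psi^2|u|^{p+1}\lesssim\|u\|_{L^2(\operatorname{supp}\psi)}^{4/d}\int\big(\psi^2|\nabla u|^2+|\nabla\psi|^2|u|^2\big).
\end{equation}
For $d\geq3$ it follows from H\"older's inequality and the Sobolev inequality for $\psi u$. For $d\leq2$ one applies the $W^{1,1}$ Sobolev inequality to $\psi|u|^2$.

\subsection{The bootstrap hypothesis}

Below, $o(1)$ refers to $b_0\to0$. Rescaled with the parameters in \eqref{data}, $v_j(0)$ equals $Q_{b_0}+\eps'$, where
\[
\|\eps'\|_2\leq\alpha_1+o(1),\qquad\|\nabla\eps'\|_2\lesssim\lambda_0,\qquad\|\eps'\|_*\lesssim\|\eps'\|_{p+1}\lesssim\lambda_0^{1/3}.
\]
Imposing \eqref{orth} therefore changes the rescaled parameters by $O(\lambda_0^{1/3})$. At $t=0$ we get
\begin{equation}\label{init}
\NN_j^{1/2}+|P(w_j)|\lesssim\lambda_0^{1/3},\qquad|E(w_j)|\lesssim\tG_{b_0}+\lambda_0^{1/3}\lesssim\Gamma_{b_j}^{1-\eta/2}.
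\end{equation}

Write $\lambda=\lambda_1$ and $s=s_1$. Assume that on an initial time interval $\max_j|r_j|\leq3$ and
\begin{equation}\label{hyp}
\begin{gathered}
|b_j|+\|\eps^j\|_{H^1}\leq\alpha,\qquad D_j\leq\Gamma_{b_j}^{1-\eta},\\
|x_j-x_{j,\infty}|\leq1,\qquad\lambda\|\nabla u\|_2\leq100m\|\nabla Q\|_2,\qquad\lambda\leq2\lambda_0 .
\end{gathered}
\end{equation}
These bounds hold strictly at $t=0$. We show that they hold strictly on the whole interval, together with \eqref{msconc}. The lemma then follows by continuity.

The source in the equation for $v_j$ is
\[
S_j=2\nabla\chi_j\cdot\nabla u+(\Delta\chi_j)u+(\chi_j^p-\chi_j)f(u).
\]
By \eqref{hyp}, $\tilde S_j$ is supported in $|y|\geq1/\lambda_j$ and is $O(1)$ in $H^{-1}$. So $v_j$ is admissible and Lemma \ref{oslem} applies. In particular $\lambda$ decreases and $|x_j(t)-z_j|\lesssim\lambda_0$. Since $s_j\sim s$, \eqref{osconc} gives $\frac12\leq b_j/b_1\leq2$ and $\Gamma_{b_j}\geq s^{-2}$. The choice of $\lambda_0$ and \eqref{xs} give $\lambda\leq e^{-\sqrt s}$. Thus every positive power of $\lambda$ is negligible compared with any power of $1/s$ or of $\Gamma_{b_j}$.

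\subsection{Local mass and local momentum}

We have $\int\|\nabla u\|_2\,dt\lesssim\int\lambda\,ds=o(1)$. So for any cut-off $\psi$ with $|\nabla\psi|\lesssim1$, the local mass $\|\psi u\|_2^2$ changes by $o(1)$. Taking $\psi=\chi_j$ and using $\NN_j=o(1)$, we get $|b_j|+\|\eps^j\|_{H^1}\leq2\alpha_1<\alpha$. By \eqref{norm} we also get
\begin{equation}\label{ext}
\|u(t)\|_{L^2(B\cap\{\min_j|x-x_{j,\infty}|\geq1\})}\leq2\alpha_1\quad\text{for every unit ball }B .
\end{equation}

The time derivative of $P(v_j)=\Im\int\chi_j^2\bar u\nabla u$ is $O(\|u\|_{H^1}^2)=O(\lambda^{-2})$. With \eqref{init}, this gives
\[
|P(w_j)|=\lambda_j|P(v_j)|\lesssim\lambda(\lambda_0^{-2/3}+s)\lesssim\lambda^{1/3}.
\]

\subsection{Local energy}

We claim that if $|\nabla\psi|\lesssim1$, then
\begin{equation}\label{Eloc}
|E_\psi(u(t))-E_\psi(u_0)|\lesssim\lambda(t)^{-2+c}.
\end{equation}
Split $[0,t]$ into at most $s(t)$ intervals $[t_k,t_{k+1}]$, each of length at most one in the variable $s$. On each of them $\lambda\sim\lambda(t_k)$. After rescaling by $\lambda(t_k)$, Lemma \ref{unit} applies with a uniform $B$.

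Let $N=\lambda(t)^{-3/2}$. By \eqref{data}, $\|\Pi_{>N}\nabla u_0\|_2\lesssim1+N^{-1}\lambda_0^{-2}\lesssim\lambda_0^{-1/2}$. Summing \eqref{u1}, we get
\[
\sup_{[0,t]}\|\Pi_{>N}\nabla u\|_2\lesssim\lambda_0^{-1/2}+\sum_k\frac{(N\lambda(t_k))^{-c}}{\lambda(t_k)}\lesssim\lambda(t)^{-1+c'}.
\]
Use this with $t=t_{k+1}$, and apply \eqref{u2} on $[t_k,t_{k+1}]$. The rescaled frequency is comparable to $\lambda(t_k)^{-1/2}$, and the rescaled cut-off has gradient $O(\lambda(t_k))$. Hence $E_\psi$ changes by $O(\lambda(t_k)^{-2+c''})$ on this interval. Summing over $k$ proves \eqref{Eloc}, with a smaller $c$.

Let $\psi_e$ vanish within distance $1$ of the points $x_{j,\infty}$ and equal $1$ at distance at least $2$ from all of them. Then $E_{\psi_e^2}(u_0)=O(1)$. Take a partition of unity $\sum_k\psi_k^2=1$ subordinate to unit balls with bounded overlap. Apply \eqref{GN} to each $\psi_e\psi_k$ and use \eqref{ext}. As $\alpha_1$ is small, the potential part of $E_{\psi_e^2}$ is absorbed by the kinetic part up to $O(1)$. So \eqref{Eloc} yields
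\begin{equation}\label{out}
\int\psi_e^2\big(|\nabla u|^2+|u|^{p+1}\big)\lesssim\lambda^{-2+c}.
\end{equation}
Together with $\NN_j\leq b_j^{30}$, this gives $\lambda\|\nabla\tilde\Xi\|_2\lesssim b_1^{15}$. In particular $\lambda\|\nabla u\|_2\leq(e^3m+o(1))\|\nabla Q\|_2$, which improves \eqref{hyp}.

By \eqref{out}, $E(v_j)=E_{\chi_j^2}(u)+O(\lambda^{-2+c})$ at all times. So \eqref{Eloc} and \eqref{init} give
\[
D_j\lesssim\frac{\lambda_j(t)^2}{\lambda_j(0)^2}\,\Gamma_{b_j(0)}^{1-\eta/2}+\lambda^c .
\]
This contains the bound on $D_j$ in \eqref{msconc}. By \eqref{osconc}, the function $\lambda_j^2\Gamma_{b_j}^{-1+\eta/2}$ is decreasing. Hence $D_j\lesssim\Gamma_{b_j}^{1-\eta/2}$, which improves the remaining bound in \eqref{hyp}. \qed

\section{Proof of the main theorems}\label{pmain}

\subsection{Convergence of the remainder}

\begin{lem}\label{conv}
Let $u$ solve \eqref{nls} on $[0,T)$. Suppose that near $T$
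\[
u=\sum_{j=1}^m\frac{e^{i\gamma_j}}{\lambda_j^{d/2}}Q_{b_j}\Big(\frac{\cdot-x_j}{\lambda_j}\Big)+\tilde\Xi,\qquad\lambda_1\|\nabla\tilde\Xi\|_2\lesssim b_1^{15}.
\]
Suppose also that all the parameters satisfy the conclusions of Lemma \ref{law}, with distinct limits $x_j(T)$. Then $u$ blows up at these points with the sharp log-log law.
\end{lem}

\begin{proof}
We have $\|u\|_{p+1}^{p+1}\lesssim\ell^{-2}$. The equation and Bernstein's inequality give, for $t<t'<T$,
\begin{equation}\label{low}
\|\Pi_{\leq N}(u(t')-u(t))\|_2\lesssim\int_t^T\Big(N^2+N^{\frac2{p+1}}\|u\|_{p+1}^p\Big).
\end{equation}
The right side is $O\big((T-t)(N^2+N^{2/(p+1)}\ell(t)^{-2p/(p+1)})\big)$. Taking $N$ fixed, we see that $u(t)$ has a weak limit $u^*$ in $L^2$.

Now take $N=b_1(t)^{10}/\ell(t)$. Since $T-t\sim\ell^2/b_1$ and $p+1\leq6$, the bound tends to $0$. Thus $\Pi_{\leq N}(u(t)-u^*)\to0$ in $L^2$. The projection $\Pi_{\leq N}$ of each bubble tends to $0$, because $N\lambda_j\to0$. Also $\|\Pi_{>N}\tilde\Xi\|_2\lesssim b_1^5$ and $\Pi_{>N}u^*\to0$. Hence $\tilde\Xi(t)\to u^*$ in $L^2$.

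Finally we replace $Q_{b_j},\lambda_j,x_j$ by $Q,\ell,x_j(T)$. This changes each rescaled bubble by $o(1)$ in $H^1$, and gives \eqref{sharp}.
\end{proof}

\subsection{Blow up at the same time and at the prescribed points}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the data \eqref{data}. While $\max_j|r_j|<3$, \eqref{xs} gives
\[
\lambda_1^2\frac{dr_j}{dt}=(1+o(1))b_1-(1+o(1))b_je^{-2r_j}.
\]
Since $\frac12\leq b_j/b_1\leq2$ and $e>2$,
\begin{equation}\label{exit}
\frac d{dt}|r_j|>0\quad\text{whenever }|r_j|\geq\tfrac12 .
\end{equation}
If $\max_j|r_j|<3$ during the whole lifespan, then $s_1\to\infty$ and $\lambda_1\to0$. For a finite lifespan this follows from $\lambda_1\|\nabla u\|_2\lesssim1$ and \eqref{xs}. For an infinite one it follows from the boundedness of $\lambda_1$.

Fix $0<\epsilon<\lambda_0/2$. For each parameter in $\mathcal K$, let $t_\epsilon$ be the first time at which $\lambda_1=\epsilon$ or $\max_j|r_j|=2$. We have just seen that this time exists. Both crossings are transversal, so $t_\epsilon$ depends continuously on the parameter. Hence the map
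\[
\mathcal F=\Big(\big(r_j(t_\epsilon)\big)_{j\geq2},\ \big(x_j(t_\epsilon)-x_{j,\infty}\big)_{j\geq1}\Big)
\]
is continuous on $\mathcal K$. On the face $r_{j,0}=\pm1$ we have $\pm r_j(t_\epsilon)>0$, by \eqref{exit}. On a face where a coordinate of $z_j-x_{j,\infty}$ equals $\pm\frac1{10d}$, the same coordinate of $x_j(t_\epsilon)-x_{j,\infty}$ has the sign $\pm$, by Lemma \ref{mslem}. By the Poincar\'e--Miranda form of Brouwer's theorem, $\mathcal F$ has a zero.

For this parameter $\lambda_1(t_\epsilon)=\epsilon$. By \eqref{exit} and Lemma \ref{oslem}, on $[0,t_\epsilon]$ we have
\begin{equation}\label{good}
|r_j(t)|\leq\tfrac12,\qquad|x_j(t)-x_{j,\infty}|\leq\lambda_j(t).
\end{equation}
Let $\epsilon\to0$ along a sequence for which these parameters converge, and let $u$ be the solution for the limit parameter. Take a compact interval $[0,t']$ on which $u$ exists and has $\max_j|r_j|<3$. By continuous dependence, $t_\epsilon>t'$ for small $\epsilon$, so $u$ satisfies \eqref{good} on $[0,t']$. Hence $u$ satisfies \eqref{good} during its whole lifespan.

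It follows that all $s_j\to\infty$, and $D_j\leq\Gamma_{b_j}$ eventually by \eqref{msconc}. Lemma \ref{law} applies to every $v_j$ with the same $T$, and $x_j(T)=x_{j,\infty}$. Lemma \ref{conv} now gives \eqref{sharp}.

It remains to prove the density. Let $b_0\to0$. By \eqref{msconc},
\[
T+\int_0^T\|u\|_{p+1}^p\,dt\lesssim\int\lambda_1^{2/(p+1)}\,ds_1\to0 .
\]
Since $u_0\rightharpoonup\varphi$ in $L^2$, \eqref{low} with $t=0$ shows that $u^*\rightharpoonup\varphi$. Also $M(u^*)=M(u_0)-mM(Q)\to M(\varphi)$. So $u^*\to\varphi$ in $L^2$. Undoing the scaling in \eqref{norm}, we see that every $\varphi\in H^1$ is a limit of such profiles.
\end{proof}

\subsection{Solutions near the ground state mass}

\begin{proof}[Proof of Theorem \ref{one}]
The scheme is that of \cite{MR05,R05}, with a corrected $b$. The conclusions are invariant under Galilean transformations, since $T-t=o(\ell(t))$. So we may assume $P(u)=0$, and the hypothesis in (2) becomes $E(u)<0$.

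By Lemma \ref{var}, $u$ is admissible, with $S=0$, as long as $E(u)\leq\alpha_*\|\nabla u\|_2^2$. This holds near a finite blow up time, and always if $E(u)<0$. Moreover $|b|+\|\eps\|_{H^1}$ is as small as we wish if $\alpha_*$ is small, and $D=\lambda^2|E(u)|$. As before, $s\to\infty$ at the end of the lifespan if the lifespan is finite or $\lambda$ is bounded. Start $s$ at $0$.

We use $\tG_b\leq b^{100}$ in \eqref{V} and define
\[
\beta(s)=\sup_{0\leq s'\leq s}\Big(b(s')-C\NN(s')+\int_{s'}^s\big(c\NN-CD-Cb^{100}\big)\Big).
\]
If $E(u)<0$ we put $+cD$ in place of $-CD$. The function $\beta$ is continuous, and $|\beta-b|\leq C\NN$ by \eqref{V}. From the definition, with new constants,
\begin{equation}\label{b1}
\beta(s'')-\beta(s')\geq\int_{s'}^{s''}\big(c\NN-CD-C\beta^{100}\big),\qquad s'\leq s'',
\end{equation}
again with $+cD$ if $E(u)<0$. By \eqref{m3}, $-\lambda_s/\lambda=\beta+O(\NN+D+\beta^{100})$. We bound $\int\NN$ by \eqref{b1} and obtain
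\begin{equation}\label{b2}
\Big|\ln\frac{\lambda(s'')}{\lambda(s')}+\int_{s'}^{s''}\beta\Big|\leq1+C\int_{s'}^{s''}(D+\beta^{100}).
\end{equation}
Fix a small constant $\alpha_2$, and then take $\alpha_*$ small depending on it.

\emph{Case 1: at some time $\bar s$ we have $\beta>0$ and $D\leq\alpha_2\beta^2$.} Let $\tau=\int_{\bar s}^s\beta$. As long as $\beta>0$ and $D\leq10\alpha_2\beta^2$, \eqref{b1} and \eqref{b2} give
\[
\beta\geq\beta(\bar s)e^{-\tau/1000},\qquad\lambda\leq e\,\lambda(\bar s)e^{-\tau/2}.
\]
These bounds imply $D\leq e^2\alpha_2\beta^2$, so they hold for all $s\geq\bar s$. Then $\tau\to\infty$, and $D\leq\beta^{100}$ for large $s$. Comparing \eqref{b1} with the equation $\beta_s=-C\beta^{100}$, we get $\beta\gtrsim s^{-1/99}$. Hence $D\leq e^{-\sqrt s}$ for large $s$.

There are arbitrarily large times at which $\NN\leq\beta^{41}$, since otherwise \eqref{b1} would make $\beta$ increase to infinity. At such a time $b\sim\beta$ and $\NN\leq b^{40}$. From then on, as long as $b\geq s^{-1/4}$, we have $D\leq\Gamma_b$ and Lemma \ref{oslem} applies. It gives $\NN\leq b^{30}$, so $b\geq\beta/2\gtrsim s^{-1/99}$. Thus $b\geq s^{-1/4}$ never fails. Lemmas \ref{law} and \ref{conv} give the sharp log-log law.

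\emph{Case 2: $\beta\leq(D/\alpha_2)^{1/2}$ at all times.} Suppose that $T<\infty$. Then \eqref{b2} gives, with $K$ depending on $E(u)$,
\[
\ln\frac{\lambda(t')}{\lambda(t'')}\leq1+K\int_{t'}^{t''}\frac{dt}\lambda .
\]
Let $t''$ be the first time after $t'$ with $\lambda(t'')=e^{-2}\lambda(t')$. We get $\lambda(t')\leq Ke^2(T-t')$. This proves (1).

To prove (2), we show that Case 2 is impossible if $E(u)<0$. Suppose $\beta>0$ at some time. While $\beta>0$ we have $D\geq\alpha_2\beta^2$, so the integrand in \eqref{b1} is at least $\frac c2\alpha_2\beta^2$. Then $\beta$ increases without bound, which is absurd. Hence $\beta\leq0$ at all times. By \eqref{b1}, $\int_0^sD\lesssim1+\int_0^s\beta^{100}$, so \eqref{b2} gives $\ln\lambda(s)\geq\frac12\int_0^s|\beta|-C$. But $\lambda$ is bounded, since $D\lesssim1$. Thus $\int_0^\infty|\beta|<\infty$ and $\int_0^\infty D<\infty$, while $D=\lambda^2|E(u)|$ is bounded below. This is a contradiction.

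For (3), note that a solution with the sharp log-log law is in Case 1. So at a late time it has $b>0$, $\NN\leq b^{30}$ and $D\leq\Gamma_b$, with $D$ as small as we wish. A solution with nearby data, after its own Galilean transformation, satisfies the same bounds up to a factor $2$ at that time. Starting its function $\beta$ there, we find that it is in Case 1. The bound $\lambda\leq e\lambda(\bar s)$ keeps $E\leq\alpha_*\|\nabla u\|_2^2$, so it stays admissible and the argument of Case 1 applies.
\end{proof}

\appendix

\section{Proof of Lemma \ref{prof}}\label{appA}

On the support of $W_b$ we have $|b|/2\leq1/(1+|y|)$. Hence $1-W_b\geq1/(1+|y|)$ everywhere. Also $W_b(y)$ is smooth in $(b,y)$, with $|\partial_bW_b|\lesssim|b|\jy^3$ and $|\partial_b^2W_b|\lesssim\jy^4$.

Let $X_K$ be the space of continuous radial real functions $g$ with $\jy^Kg\in L^\infty$, and let $G_b=(-\Delta+1-W_b)^{-1}$. For large $R=R(K)$, the function $\psi=(R^2+|y|^2)^{-K/2}$ satisfies
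\[
(-\Delta+1-W_b)\psi\geq\frac\psi{2(1+|y|)} .
\]
By the maximum principle, $G_b$ preserves positivity and maps $X_{K+1}$ to $X_K$ uniformly in $b$. The identity $G_b-G_{b'}=G_b(W_b-W_{b'})G_{b'}$ then shows that $b\mapsto G_b$ is $C^1$ as a family of operators from $X_{K+11}$ to $X_K$.

Take $K=100d+10$, so that $pK\geq K+11$. The map $U\mapsto|U|^p$ is $C^1$ from $X_K$ to $X_{pK}$. We solve $U=G_b(|U|^p)$ in $X_K$ near $(b,U)=(0,Q)$. The differential $1-G_0pV$ is a compact perturbation of the identity. It is injective because $L_+$ has no radial kernel. The implicit function theorem gives a $C^1$ family $U_b\in X_K$, and $U_b>0$.

By the equation, $\Delta U_b$ is $C^1$ in $b$ with values in $X_{K-4}$. For radial functions this gives the same for $\nabla U_b$ and $\nabla^2U_b$. Since $|\Delta U_b|\lesssim U_b$, Harnack's inequality and interior estimates give $|\nabla U_b|\lesssim U_b$. Differentiating the equation in $b$, we find
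\[
b^{-1}\partial_bU_b\to\tfrac12L_+^{-1}(|y|^2Q)=\tfrac12\rho\quad\text{in }X_K\text{ as }b\to0 .
\]
Here we used that $U_b=G_b(U_b^p)$ is bounded in $X_{pK-1}$. Thus $b^{-1}\frac d{db}M(Q_b)\to(Q,\rho)>0$. This proves (1) and (2).

Let $k=-\partial_rU_b/U_b$, which is uniformly bounded. Beyond a fixed radius, $U_b^{p-1}<1-W_b$. There $r^{d-1}\partial_rU_b$ increases to $0$, so $k>0$. Moreover
\[
k'=k^2-\frac{d-1}rk-1+W_b+U_b^{p-1}.
\]
Let $b_n\to0$ and $|b_n|r_n\to z\in(0,2)$. Along a subsequence, the translates $k(r_n+\cdot)$ converge to a bounded nonnegative solution of $k'=k^2-(1-z^2/4)$ on $\R$. The only such solution is the constant $\sqrt{1-z^2/4}$. Integrating $k$ and using dominated convergence gives the first part of (3). For $r\geq2/|b|$ we have $W_b=0$ and $\Delta U_b\geq\frac14U_b$. The second part of (3) follows by comparison with $e^{-r/2}$. \qed

\section{The Spectral Property fails in high dimensions}\label{appB}

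This observation is not used in the proofs. We make no claim of priority for it: the paper \cite{MMSZ} mentions further recent work on the Spectral Property, which we have not been able to consult.

Keep the notation of the proof of Lemma \ref{Qbound}. The equation for $Q$ gives $2\tau k'+d\,k-\tau k^2=V-1$, and so
\[
\big(\tau^{d/2+1}Q^2k'\big)'=\tfrac12\tau^{d/2}Q^2k\big(k-\tfrac2dV\big).
\]
The ratio $k/V=d\,nn'$ is increasing, so the right side changes sign only from $-$ to $+$. As $\tau^{d/2+1}Q^2k'$ vanishes at $0$ and $\infty$, we get $k'\leq0$. Convexity of $n$ gives $k'\geq-k^2/d$. In terms of $\theta=\tau k$,
\[
2\theta(1-\theta/d)\leq r\theta_r\leq2\theta,\qquad r^2V=r^2+r\theta_r+\theta(d-2-\theta).
\]
Thus $0.6\leq\theta/d\leq0.7$ on an interval of length at least $\frac12\ln\frac76$ in the variable $\ln r$. There $\frac2d\theta r^2V\geq0.28\,d^2$ if $d$ is large.

Let $\xi$ be a translate of a fixed bump function, supported in this interval, and let $Y_2$ be a normalized spherical harmonic of degree two. Then $\eps=r^{1-d/2}\xi(\ln r)Y_2$ satisfies all the orthogonality conditions of the Spectral Property. For this $\eps$, the form \eqref{MRform} equals
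\[
\int\Big[\xi'^2+\Big(\Big(\frac d2+1\Big)^2-\frac{2p}d\,\theta r^2V\Big)\xi^2\Big]\,d(\ln r),
\]
which is negative for large $d$.

\end{document}
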